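\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.3in]{geometry}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ori}{\mathrm{or}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\longrightarrow}

\title{Optimal stability ranges for unordered configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

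\begin{abstract}
We determine the optimal slope of homological stability for the unordered configuration spaces of every connected open manifold of finite type, over every field. In dimension at least three and odd characteristic $p$ it is $2(p^2-p-1)/p^2$, whatever the manifold, and with $\bZ[\frac12]$ coefficients it is $10/9$. Here we also find the optimal constant term and, under mild hypotheses, the first unstable degree for every number of points. Rationally the slope is determined by the intersection product.

We also treat labelled configurations, and obtain the optimal linear range for the periodicity of mod $p$ Betti numbers on closed manifolds of dimension at least three.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

Let $M$ be a smooth connected manifold of dimension $d \geq 2$ which is the interior of a compact manifold with non-empty boundary, and let $X$ be a path-connected space. Write $\widetilde{C}_n(M) \subset M^n$ for the space of $n$ distinct ordered points, and
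$$C_n(M;X) := \widetilde{C}_n(M) \times_{\Sigma_n} X^n, \qquad C_n(M) := C_n(M;*).$$
Bringing in a new point from the boundary defines $s : C_n(M;X) \to C_{n+1}(M;X)$. Randal-Williams \cite[Theorem A]{RW} proved that $s$ is split injective on homology, and an isomorphism in degrees $2* \leq n$. We ask how far this range really extends, for a given manifold and given coefficients.

For a field $\bF$ put
$$\rho(n) := \inf\{ i \mid H_i(C_n(M;X), C_{n-1}(M;X);\bF) \neq 0\}, \qquad \lambda := \liminf_{n \to \infty} \rho(n)/n,$$
where $C_{-1} = \emptyset$. By injectivity, $\rho(n)$ is the first degree in which $s : C_{n-1}(M;X) \to C_n(M;X)$ is not a homology isomorphism. We call $\lambda$ the \emph{slope}.

\begin{MainThm}\label{thm:Main}
Let $d \geq 3$, let $\bF = \bF_p$ with $p$ odd, and suppose that $b := \dim H_1(M \times X;\bF)$ is finite. Then the slope is
$$\lambda_p := \frac{2(p^2-p-1)}{p^2}.$$
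More precisely, $\rho(n) \geq \lambda_p n - c$ for all $n$, where $c := (\lambda_p - 1)b + 1 - \frac{2}{p} + \kappa$ and
$$\kappa := \begin{cases}
2\lambda_p - 3 & \text{if $p \geq 5$, $d=4$, $M$ is orientable and}\\
 & \text{the intersection form on $H_2(M;\bF)$ is zero,}\\
\frac{p}{4}\dim H_1(X;\bF) & \text{if $p \geq 5$ and $d=3$,}\\
0 & \text{otherwise.}
\end{cases}$$
Equality holds for infinitely many $n$, except perhaps when $d=3$ and $\kappa \neq 0$.
\end{MainThm}

\begin{MainThm}\label{thm:Half}
Let $d \geq 3$, let $X$ have finitely generated homology groups, and let $H_1(M \times X;\bZ[\frac12])$ be generated by $b$ elements. Then $s : C_n(M;X) \to C_{n+1}(M;X)$ is a $\bZ[\frac12]$-homology isomorphism in degrees $9* \leq 10n+6-b$. The slope $10/9$ cannot be improved for any $M$ and $X$, nor can the constant term if $b = \dim H_1(M \times X;\bF_3)$.
\end{MainThm}

For many manifolds we can give $\rho(n)$ itself. For an odd prime $p$ put
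\begin{align*}
\varphi(n) &:= 2\lfloor n/p \rfloor + 2 \lfloor n/p^2 \rfloor,\\
D(n) &:= \max\{a + 3e + \varphi(n-a-ep) \mid 0 \leq a \leq b,\ e \in \{0,1\},\ a+ep \leq n\}.
\end{align*}
In characteristic zero put $\varphi := 0$ and $D(n) := \min(n,b)$.

\begin{MainThm}\label{thm:Exact}
Let $\bF$ be $\bQ$ or $\bF_p$ with $p$ odd, and let $b := \dim H_1(M \times X;\bF)$ be finite. Suppose that one of the following holds:
\begin{enumerate}[(i)]
\item $d \geq 5$; or $d=4$ and $M$ is non-orientable; or $d=3$ and $H_1(X;\bF)=0$;
\item $d=4$, $M$ is orientable, and the intersection form on $H_2(M;\bF)$ is non-zero.
\end{enumerate}
Then $\rho(n) \geq 2n - D(n)$. Equality holds for every $n$ if $H_2(M \times X;\bF) \neq 0$ in case (i), and if $\dim H_2(M;\bF) \geq 2$ in case (ii).
\end{MainThm}

Without labels we determine the slope in all cases. Write $\bQ^{\ori}$ for the orientation local system of $M$, and $v \cdot v'$ for the intersection product, which takes values in homology twisted by it. The least element of the empty set is $\infty$.

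\begin{MainThm}\label{thm:Slopes}
Let $X=*$.
\begin{enumerate}[(i)]
\item In characteristic $2$ the slope is $1/2$.
\item In odd characteristic $p$ the slope is $\lambda_p$ if $d \geq 3$, and $(p-1)/p$ for an orientable surface. It is $\infty$ for the M\"obius band, and $1$ for every other non-orientable surface.
\item In characteristic $0$ and for $d$ odd, the slope is the least even $j>0$ with $H_j(M;\bQ) \neq 0$. For $d$ even it is $\min(\mu_1,\mu_2)$, where
\begin{align*}
\mu_1 &:= \min\{j \mid j>0 \text{ even, and } v \cdot v = 0 \text{ for some } 0 \neq v \in H_j(M;\bC)\},\\
\mu_2 &:= \min\{\tfrac12(d-1+j) \mid j \text{ odd, and } H_j(M;\bQ^{\ori}) \neq 0\}.
\end{align*}
\end{enumerate}
\end{MainThm}

Closed manifolds have no stabilisation maps, but their mod $p$ Betti numbers are eventually periodic. We obtain the optimal linear range for this.

\begin{MainThm}\label{thm:Closed}
Let $M$ be a closed connected manifold of dimension $d \geq 3$, let $p$ be an odd prime, and let $c$ be the constant of Theorem \ref{thm:Main} for $M \setminus *$ and $X=*$. Put $\ell=1$ if $d$ is odd and $\ell=p$ if $d$ is even. Then
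$$\dim H_i(C_n(M);\bF_p) = \dim H_i(C_{n+\ell}(M);\bF_p) \quad \text{for} \quad i < \lambda_p(n+1) - c.$$
For infinitely many $n$ this equation fails in degree $i = \lambda_p(n+1)-c$.
\end{MainThm}

\begin{rem}
Stability is due to McDuff \cite{McDuff}, and slope $1/2$ to Segal \cite{Segal}. Rational ranges of slope $1$ were proved by Church \cite{Church}, Randal-Williams \cite{RW} and Knudsen \cite{Knudsen}, with improvements in \cite{Church, Knudsen} when low-degree Betti numbers vanish. For $d \geq 3$, Kupers and Miller \cite{KM} and independently Cantero and Palmer \cite{CP} obtained slope $1$ with $\bZ[\frac12]$ coefficients. The closest result we know to Theorem \ref{thm:Main} is \cite[Remark 4.5]{KM}. It gives the smaller slope $\min(\frac{d-1}{2}, \frac{2p-3}{p})$, provided that $M$ becomes $\bR^d$ on removing a subset of codimension at least two.

When $d$ is odd or $\bF = \bF_2$, the Betti numbers of $C_n(M)$ were computed by B\"odigheimer, Cohen and Taylor \cite{BCT}, and those unlabelled cases of our theorems could be extracted from their formula. No general formula is known for $d$ even and $p$ odd. In Theorem \ref{thm:Slopes}, the cases of characteristic $2$ and of orientable surfaces in odd characteristic are included for completeness; the latter follows from work of Himes \cite{Himes} and of Bianchi and Stavrou \cite{BS}. The period in Theorem \ref{thm:Closed} is due to Randal-Williams \cite{RW} for $d$ odd and to Kupers and Miller \cite{KMClosed} for $d$ even. What we add there is the range and its optimality.

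Our main tool is the spectral sequence of Cohen--Taylor \cite{CT} and Totaro \cite{Totaro}, to which we apply homotopy orbits. This is similar in spirit to the use of Knudsen's higher enveloping algebras \cite{KnudsenHEA} in \cite{CZ}. Estimating the slopes of Dyer--Lashof monomials is also the starting point of \cite{KM, CP}.
\end{rem}

\begin{rem}
We do not find the optimal constant when $d=3$, $p \geq 5$ and $H_1(X;\bF_p) \neq 0$, nor the rational slope for arbitrary labels. We also give no formula for every $\rho(n)$ outside Theorem \ref{thm:Exact}. Such a formula must involve more than Betti numbers: $S^2 \times \bR^2$ and $\bC\bP^2 \setminus *$ have rational slopes $2$ and $\infty$, and have different optimal constants for each $p \geq 5$.
\end{rem}

\subsection{Outline}

In \S\ref{sec:Powers} we estimate the degrees of generators in the homology of extended powers. In \S\ref{sec:SS} we construct a spectral sequence from extended powers to the relative homology of $s$. In \S\ref{sec:Range} we use it to prove Theorems \ref{thm:Main}, \ref{thm:Half} and \ref{thm:Exact}, apart from some statements about orientable $4$-manifolds. These need a differential, and are proved in \S\ref{sec:Four}. Theorem \ref{thm:Slopes} is proved in \S\ref{sec:Rational} and \S\ref{sec:Surfaces}, and Theorem \ref{thm:Closed} in \S\ref{sec:Closed}.

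\section{Extended powers}\label{sec:Powers}

Until the end of \S\ref{sec:Four}, coefficients are in $\bF = \bF_p$ with $p$ odd, or in $\bF=\bQ$. In the latter case we put $p=\infty$ and disregard all Dyer--Lashof operations. We write $S_*$ for singular chains. Complexes carry a \emph{weight} as well as a degree, and only the degree contributes to signs.

For a complex $L$ in non-negative degrees and positive weights, put
$$\bP(L) := \bigoplus_{m \geq 0} H_*\big((L^{\otimes m})_{h\Sigma_m}\big).$$
This is a graded-commutative algebra which depends functorially on $H_*(L)$. By \cite[I \S 4]{CLM} or \cite[Theorem IX.2.1]{BMMS}, it is the free graded-commutative algebra on the elements
$$\beta^{e_1}Q_{j_1} \cdots \beta^{e_r}Q_{j_r} u, \qquad r \geq 0, \quad e_i \in \{0,1\}, \quad j_i \geq 1, \quad j_i \leq j_{i+1} - e_{i+1},$$
where $u$ runs through a basis of $H_*(L)$. Here $Q_j g$ is defined when $j \equiv \deg g \bmod 2$. It has weight $p \wt g$ and degree $p \deg g + j(p-1)$, and $\beta$ lowers degree by one. We call these elements \emph{generators}, and their non-zero products \emph{monomials}.

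Define the \emph{defect} of a homogeneous element by
$$\delta(g) := 2\wt g - \deg g.$$
It is additive on products and has the parity of the degree. Put $\eps := 2 - \lambda_p = (2p+2)/p^2$. The function $\varphi$ is non-decreasing and superadditive, and $\varphi(n) \leq \eps n$. Call a generator $g$ \emph{tame} if $\delta(g) \leq \varphi(\wt g)$. A product of tame generators satisfies the same inequality.

Let $\sigma$ have weight $1$ and degree $0$. The following generators will govern the stable range.
$$\begin{array}{c|ccc}
 & Q_2\sigma & \alpha := \beta Q_2 \sigma & z := \beta Q_1 \alpha\\ \hline
\text{weight} & p & p & p^2\\
\text{degree} & 2p-2 & 2p-3 & 2p^2-2p-2\\
\text{defect} & 2 & 3 & 2p+2
\end{array}$$

\begin{lem}\label{lem:Tame}
Suppose that $H_*(L)$ has a basis consisting of $\sigma$ and of elements of defect at most $1$. Then the generators of $\bP(L)$ which are not tame are $\sigma$, $\alpha$, and the basis elements of defect $1$ and weight less than $p$. For $p$ finite, $z$ is the only tame generator with $\delta = \eps \wt$.
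\end{lem}
\begin{proof}
This is clear over $\bQ$, so let $p$ be finite. Basis elements of defect at most $0$ are tame, as are those of defect $1$ and weight at least $p$. All of these have $\delta < \eps \wt$, since $\eps p > 2$. For $j \geq 1$ we have
\begin{equation}\label{eq:Defect}
\delta(\beta^e Q_j g) = p\,\delta(g) - j(p-1) + e < p\,\delta(g).
\end{equation}
So an operation applied to a tame generator gives a tame one with $\delta < \eps\wt$. It remains to apply operations to the exceptions.

If $\delta(g)=1$, then \eqref{eq:Defect} is at most $2$. If $g=\sigma$, then $j \geq 2$, and \eqref{eq:Defect} is at most $2$ unless the result is $\alpha$. A generator of weight at least $p$ and defect at most $2$ is tame and has $\delta < \eps\wt$. Finally, if $g = \alpha$, then \eqref{eq:Defect} is at most $2p+2 = \varphi(p^2) = \eps p^2$, with equality only for $z$.
\end{proof}

\section{A spectral sequence}\label{sec:SS}

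Put $Y := M \times X$. For a finite set $B$ of size $k \geq 1$, let $\cL_B$ be the local system on $M$ whose stalk at $x$ is $H_{(d-1)(k-1)}(\widetilde{C}_B(U))$, where $U$ is a small ball around $x$ and configurations are indexed by $B$. We write $\cL_k$ when $B = \{1,\ldots,k\}$.

We recall the following from Cohen's calculation \cite[III]{CLM}. The top homology group $\Lie_k := H_{(d-1)(k-1)}(\widetilde{C}_k(\bR^d))$ has a basis of iterated Browder brackets
$$[\cdots[[x_1, x_{\tau(2)}], x_{\tau(3)}], \ldots, x_{\tau(k)}], \qquad \tau \text{ a permutation of } \{2,\ldots,k\}.$$
In particular it restricts to the regular representation of $\Sigma_{k-1}$. Transposing the two innermost letters multiplies such a bracket by $(-1)^d$. A reflection of $\bR^d$ acts by $(-1)^{k-1}$, so $\cL_k$ is $\Lie_k$ twisted by the $(k-1)$st power of the orientation character.

Define a complex of weight $k$ by
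$$L_k := \big(S_*(M;\cL_k) \otimes S_*(X)^{\otimes k}\big)_{h\Sigma_k}[(d-1)(k-1)].$$
Thus $L_1 \simeq S_*(Y)$. Let $\sigma \in H_0(L_1)$ be the class of a point, and put
$$E(M) := \bP\Big(\bigoplus_{k \geq 1} L_k\Big) = \bigotimes_{k \geq 1} \bP(L_k), \qquad \bar{E} := E(M)/\sigma E(M).$$
We give the $m$th extended power of $L_k$ \emph{filtration} $m(k-1)$. The part of filtration zero is then $\bigoplus_n H_*(Y^n_{h\Sigma_n})$.

\begin{prop}\label{prop:SS}
There is a spectral sequence with first page $E(M)$ converging to $\bigoplus_n H_*(C_n(M;X))$, with the following properties.
\begin{enumerate}[(i)]
\item The differentials preserve weight and lower degree by one. The $r$th differential raises filtration by $r$. The edge homomorphism to filtration zero is induced by $C_n(M;X) \simeq (\widetilde{C}_n(M) \times X^n)_{h\Sigma_n} \to Y^n_{h\Sigma_n}$.
\item An embedding $M' \sqcup M'' \to M$ of $d$-manifolds induces a pairing of spectral sequences. On the first page it is the product $E(M') \otimes E(M'') \to E(M)$.
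\item It maps to a spectral sequence with first page $\bar{E}$ which converges to
$$\bigoplus_n H_*(C_n(M;X), C_{n-1}(M;X)).$$
\end{enumerate}
\end{prop}
\begin{proof}
Let $\iota : \widetilde{C}_n(M) \to M^n$ be the inclusion. For a partition $\pi$ of $\{1,\ldots,n\}$, let $M^\pi \subset M^n$ be the locus where coordinates in the same block agree. The sheaf $R^i\iota_*\bF$ vanishes unless $i = (d-1)q$. In that case it is the sum, over partitions $\pi$ with $n-q$ blocks, of the local systems $\boxtimes_{B \in \pi} \cL_B^\vee$ on $M^\pi$. This is shown in the proof of \cite[Theorem 1]{Totaro} for oriented $M$.

The summand belonging to $\pi$ is the image of the top direct image sheaf of the larger open set $\prod_{B \in \pi} \widetilde{C}_B(M) \subset M^n$. So the map from the sum of these local systems is canonical and $\Sigma_n$-equivariant. That it is an isomorphism is a local statement, and therefore needs no orientation.

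Filter $R\iota_*\bF$ by its canonical truncations and take derived sections over $M^n$, using Godement resolutions. We obtain a finitely filtered complex of $\Sigma_n$-modules, functorial for maps of the pair $(M^n,\widetilde{C}_n(M))$. Its graded pieces have finite-dimensional cohomology. Its dual is therefore an equivariant filtered model for $S_*(\widetilde{C}_n(M))$, with $q$th graded piece equivalent to
$$\bigoplus_{|\pi| = n-q}\ \bigotimes_{B \in \pi} S_*(M;\cL_B)[(d-1)(|B|-1)].$$
Tensor with $S_*(X)^{\otimes n}$ and take homotopy orbits. The result is a finitely filtered model for $S_*(C_n(M;X))$. A partition with $m_k$ blocks of size $k$ has stabiliser $\prod_k \Sigma_k \wr \Sigma_{m_k}$, so its orbit contributes $\bigotimes_k (L_k^{\otimes m_k})_{h\Sigma_{m_k}}$. This identifies the first page. Property (i) holds because the lowest truncation is $\bF \to R\iota_*\bF$.

An embedding as in (ii) gives a map of pairs
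$$\big((M')^{n'} \times (M'')^{n''},\ \widetilde{C}_{n'}(M') \times \widetilde{C}_{n''}(M'')\big) \lra \big(M^{n'+n''}, \widetilde{C}_{n'+n''}(M)\big).$$
If $\pi$ is a union of partitions of the first $n'$ and the last $n''$ letters, its summand pulls back to the corresponding summand. All other summands pull back to zero. With the K\"unneth theorem this gives (ii).

The stabilisation map comes from an embedding $M \sqcup \bR^d \to M$ which is isotopic to the identity on $M$, by placing one point in $\bR^d$. It therefore induces a map of filtered complexes, which on the first page is multiplication by $\sigma$. This is injective, so the filtered mapping cone has first page $\bar{E}$, proving (iii).
\end{proof}

We write $\partial$ for the first differential. Differentials raise defect by one, and no class of filtration zero is a boundary. A bound $\delta \leq K$ on some page of the relative spectral sequence in weight $n$ gives $\rho(n) \geq 2n-K$.

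\section{The stable range}\label{sec:Range}

In this section $d \geq 3$. Choose a basis $y_1, \ldots, y_b$ of $H_1(Y)$ represented by loops.

\subsection{Vanishing}

\begin{lem}\label{lem:Lk}
For $k \geq 2$, every class in $H_*(L_k)$ has defect at most $1$. For $2 \leq k < p$, let $b_k$ be the dimension of the part of defect $1$. Then $b_k=0$, with two exceptions: $b_2 = 1$ if $M$ is an orientable $4$-manifold, and $b_k \leq \dim H_1(X)$ if $d=3$.
\end{lem}
\begin{proof}
The complex $L_k$ lies in degrees at least $(d-1)(k-1)$. This is at least $2k$ if $d \geq 5$, or if $d=4$ and $k \geq 3$. For $d=4$ and $k=2$, the group $\Sigma_2$ acts trivially on $\Lie_2$. So $H_3(L_2) = H_0(M;\bF^{\ori})$, which is $\bF$ if $M$ is orientable and zero otherwise.

Let $d=3$. Each basic bracket is negated by a transposition, so $(\Lie_k)_{\Sigma_k} = 0$. The group $H_{2k-2}(L_k)$ is a quotient of this, so the defect is at most $1$. If $k<p$, taking $\Sigma_k$-coinvariants is exact. In the K\"unneth decomposition of $H_{2k-1}(L_k)$, the term involving $H_1(M;\cL_k)$ then vanishes for the same reason. What remains is
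$$\big(H_0(M;\cL_k) \otimes H_1(X^k)\big)_{\Sigma_k} \cong H_0(M;\cL_k)_{\Sigma_{k-1}} \otimes H_1(X).$$
This is a quotient of $(\Lie_k)_{\Sigma_{k-1}} \otimes H_1(X) \cong H_1(X)$.
\end{proof}

So Lemma \ref{lem:Tame} applies. The generators of $\bar{E}$ which are not tame are the $y_i$, the class $\alpha$, and $b_k$ classes of weight $k$ and defect $1$ for each $2 \leq k<p$. All of them have odd degree, so each occurs at most once in a monomial. This has two consequences. First,
\begin{equation}\label{eq:DBound}
\delta(m) \leq D(\wt m)
\end{equation}
for each monomial $m$ of $\bar{E}$ whose non-tame factors are among $y_1, \ldots, y_b, \alpha$. Second, for $p$ finite, every monomial of $\bar{E}$ satisfies
\begin{equation}\label{eq:LinBound}
\delta(m) \leq \eps \wt m + c_0 + \sum_{2 \leq k < p} b_k \max(0, 1-k\eps),
\end{equation}
where
$$c_0 := (1-\eps)b + 3 - p\eps = (\lambda_p-1)b + 1 - \tfrac{2}{p}.$$
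In the same way $D(n) \leq \eps n + c_0$.

The sum in \eqref{eq:LinBound} vanishes for $p=3$, as then $\eps = 8/9$. Let $p \geq 5$, so that $\eps<\frac12$. For an orientable $4$-manifold the sum is $1-2\eps = 2\lambda_p-3$. For $d=3$ it is at most $\frac{1}{2\eps}\dim H_1(X) \leq \frac{p}{4}\dim H_1(X)$. In all other cases it is zero.

\subsection{Non-vanishing}

Let $N \subset M$ be the interior of a closed regular neighbourhood $\bar{N}$ of an embedded wedge of circles which generates $\pi_1(M)$.

\begin{lem}\label{lem:Realise}
Every monomial in $y_1, \ldots, y_b$, $Q_2\sigma$, $\alpha$ and $z$ is the image of a homology class of some $C_n(N;X)$ under the edge homomorphism. In particular it comes from a permanent cycle of $E(N)$, and it survives in the relative spectral sequence for $M$.
\end{lem}
\begin{proof}
The operations $Q_1$ and $Q_2$ are defined on the homology of $E_3$-algebras, $Q_2$ being Cohen's top operation \cite[III, Theorems 1.1 and 1.3]{CLM}. So $Q_2\sigma$, $\alpha$, $z$ and their products come from $\coprod_n C_n(\bR^3)$, and hence from configurations in a ball in $N$. As $d \geq 3$, we may represent the $y_i$ by loops in $N \times X$ whose projections to $N$ miss each other and this ball. Letting one labelled point run around each of the required loops gives the class we want. Its image in $\bar{E}$ is non-zero and has filtration zero, so it is not a boundary.
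\end{proof}

For $p$ finite we apply this to
$$T_k := y_1 \cdots y_b\, \alpha\, z^k, \qquad \wt T_k = n_k := b+p+kp^2, \qquad \delta(T_k) = \eps n_k + c_0,$$
and obtain
\begin{equation}\label{eq:Upper}
\rho(n_k) \leq \lambda_p n_k - c_0 \qquad \text{for all } k \geq 0.
\end{equation}
If $b$ were infinite, the classes $y_1\cdots y_n$ would give $\rho(n) \leq n$. So the finiteness hypothesis in Theorem \ref{thm:Main} is necessary.

\subsection{Proofs of Theorems \ref{thm:Main}, \ref{thm:Half} and \ref{thm:Exact}}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
By \eqref{eq:LinBound} and \eqref{eq:Upper} the slope is $\lambda_p$. They also give the remaining claims, unless $p \geq 5$ and $M$ is an orientable $4$-manifold. In that case, if the intersection form is non-zero, Proposition \ref{prop:Killed} below gives $\rho(n) \geq 2n - D(n) \geq \lambda_p n - c_0$, and equality holds at $n_k$ by \eqref{eq:Upper}. If the form is zero, \eqref{eq:LinBound} gives the stated bound, and equality holds at $n_k+2$ by Proposition \ref{prop:Survives} below.
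\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Half}]
For each odd $p$ we have $\eps \leq 8/9$ and $\dim H_1(Y;\bF_p) \leq b$. Every generator of $\bar{E}$ satisfies $\delta \leq \frac89 \wt$, with two kinds of exception. Each $y_i$ exceeds this by $\frac19$, and for $p=3$ the class $\alpha$ exceeds it by $\frac13$. Hence $9\rho(n+1) \geq 10(n+1) - b - 3$ for every odd $p$. The relative homology groups are finitely generated, so they vanish with $\bZ[\frac12]$ coefficients in degrees $9* \leq 10n+6-b$. Optimality follows from \eqref{eq:Upper} for $p=3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Exact} in case (i)]
Here all $b_k$ vanish, so \eqref{eq:DBound} holds for every monomial and $\rho(n) \geq 2n-D(n)$. Choose $a$ and $e$ attaining the maximum in $D(n)$, and write $n-a-ep = kp^2+lp+r$ with $0 \leq l,r<p$. Put
\begin{equation}\label{eq:Top}
m := y_1 \cdots y_a\, \alpha^e\, (Q_2\sigma)^l z^k.
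\end{equation}
Over $\bQ$ take instead $a = \min(n,b)$, $r=n-a$ and $m = y_1\cdots y_a$. For $0 \neq v \in H_2(Y)$, the class $mv^r \in \bar{E}$ is non-zero, of weight $n$ and defect $D(n)$. It supports no differential, since its defect is maximal. It is not a boundary, since it has filtration zero. So $\rho(n) = 2n-D(n)$.
\end{proof}

\section{Orientable four-manifolds}\label{sec:Four}

Let $M$ be an oriented $4$-manifold. There is now one more non-tame generator, the class $w \in H_3(L_2)$ of weight $2$ and defect $1$. Write $\langle -,- \rangle$ for the intersection form on $H_2(M)$, and also for its pullback to $H_2(Y)$. We use a basis of $H_2(Y)$ adapted to the K\"unneth decomposition, so that it contains a basis of $H_2(M)$.

With a suitable choice of $w$, for $v_1, \ldots, v_r \in H_2(Y)$ we have
\begin{equation}\label{eq:Diff}
\partial(v_1 \cdots v_r) = w \sum_{i<j} \langle v_i, v_j \rangle \prod_{l \neq i,j} v_l.
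\end{equation}
Indeed, $v_1 \cdots v_r$ is the image of the cross product in the spectral sequence formed before taking homotopy orbits. That is the dual of Totaro's spectral sequence, tensored with $H_*(X^r)$. Its first differential sends the generator supported on $\{x_i=x_j\}$ to the class of that diagonal \cite{Totaro}. Dually it is the sum of the Gysin maps of the diagonals, which gives \eqref{eq:Diff}.

Put $M' := M \setminus \bar{N}$. By general position $M' \to M$ is $2$-connected, so $H_2(M' \times X) \to H_2(Y)$ is onto. Applying Proposition \ref{prop:SS}(ii) to $N \sqcup M' \to M$ gives
\begin{equation}\label{eq:Leibniz}
\partial(mf) = (\partial m) f \pm m\, \partial f
\end{equation}
whenever $m$ comes from $E(N)$ and $f$ is a polynomial in $H_2(Y)$.

\begin{prop}\label{prop:Killed}
If the intersection form is non-zero, then every monomial of $\bar{E}$ of weight $n$ and defect greater than $D(n)$ is in the image of $\partial$.
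\end{prop}
\begin{proof}
By \eqref{eq:DBound} such a monomial is $wm$, where $m$ has weight $n-2$, is not divisible by $w$, and has $\delta(m) \geq D(n)$. Let $m_0$ be obtained from $m$ by deleting the factors of non-positive defect, and let $r$ be their total weight. Then
$$D(n) \leq \delta(m) \leq \delta(m_0) \leq D(n-2-r) \leq D(n),$$
so all these numbers are equal. Thus the deleted factors have defect zero. As $D(n'+p) \geq D(n')+2$ for every $n'$, we also get $r+2<p$.

The deleted factors have weight less than $p$, so they lie in $H_2(L_1)$, $H_4(L_2)$ or $H_6(L_3)$. By \eqref{eq:Defect}, the factors of $m_0$ are obtained from $\sigma$, $w$ or the $y_i$ by applying operations, possibly none. The map $N \to M$ is $1$-connected, so it induces a surjection on $H_i(L_k)$ for $i \leq 3(k-1)+1$, and on the summands $H_1(M) \otimes H_1(X)$ and $H_2(X)$ of $H_2(Y)$. Hence $m = m_N f$, where $m_N$ comes from $E(N)$ and $f \in \Sym^j H_2(M)$ is a monomial with $j \leq r$.

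Since $j+2<p$, the contraction $\Sym^{j+2}H_2(M) \to \Sym^j H_2(M)$ in \eqref{eq:Diff} is dual to multiplication by a non-zero quadratic form in a polynomial ring. It is therefore surjective, and there is a $g \in \Sym^{j+2}H_2(M)$ with $\partial g = wf$. By \eqref{eq:Leibniz},
$$\partial(m_N g) = (\partial m_N)g \pm wm.$$
The first term on the right is a combination of monomials with the same weight and defect as $wm$, each having at least $j+2$ factors in $H_2(M)$. The result follows by downward induction on $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Exact} in case (ii)]
By Proposition \ref{prop:Killed}, the second page has defect at most $D(n)$ in weight $n$, so $\rho(n) \geq 2n-D(n)$. Suppose that $\dim H_2(M) \geq 2$. After extending scalars to the algebraic closure there is a $0 \neq v \in H_2(M)$ with $\langle v,v \rangle = 0$. Let $m$ and $r$ be as in \eqref{eq:Top}. By Lemma \ref{lem:Realise}, \eqref{eq:Diff} and \eqref{eq:Leibniz}, we have $\partial(mv^r)=0$. On the second page $mv^r$ has maximal defect and filtration zero, so it survives.
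\end{proof}

\begin{prop}\label{prop:Survives}
If $p \geq 5$ is finite and the intersection form is zero, then $wT_k$ survives in the relative spectral sequence. Hence $\rho(n_k+2) = \lambda_p(n_k+2) - c_0 - (2\lambda_p-3)$.
\end{prop}
\begin{proof}
The class $wT_k$ attains the bound \eqref{eq:LinBound}, so it supports no differential. It has filtration $1$, so it can only be hit by $\partial$, from filtration zero. It is enough to show that $\partial m=0$ for every monomial $m$ of filtration zero, weight $n_k+2$ and defect $\delta(T_k)$.

Suppose that $m$ omits $t$ of the $y_i$, and put $u=1$ if it omits $\alpha$ and $u=0$ if not. Its tame part has weight $kp^2+t+up+2$ and defect $k(2p+2)+t+3u$. Using $\eps<\frac12$ and $\eps p \leq \frac{12}{5}$, we find
$$t+3u \leq \varphi(t+up+2) < \tfrac12(t+2) + \tfrac{12}{5}u.$$
This forces $t+u \leq 1$. As $\varphi(3)=0$ and $\varphi(p+2)=2$, the first inequality then forces $t=u=0$.

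So the tame part has weight $kp^2+2$ and defect $\eps kp^2$. Its factors of weight one have non-positive defect, and their number is $2$ modulo $p$. Its other factors have weight divisible by $p$ and satisfy $\delta \leq \eps\wt$. Hence there are exactly two factors of weight one, both of defect zero, and by Lemma \ref{lem:Tame} the other factors are all $z$. Thus $m = T_k vv'$ with $v,v' \in H_2(Y)$. By Lemma \ref{lem:Realise}, \eqref{eq:Diff} and \eqref{eq:Leibniz}, we get $\partial m = \pm\langle v,v'\rangle wT_k = 0$.
\end{proof}

\section{Rational coefficients}\label{sec:Rational}

We now prove Theorem \ref{thm:Slopes}(iii). Let $V := \widetilde{H}_*(M;\bQ)$, in weight $1$. For $d$ even, let $W$ be the space of weight $2$ with $W_{d-1+j} := H_j(M;\bQ^{\ori})$. For $d$ odd let $W := 0$.

We use Knudsen's theorem \cite[Theorem 1.1]{Knudsen}, rewritten by Poincar\'e duality. It says that $\bigoplus_n H_*(C_n(M);\bQ)$ is the homology of the Chevalley--Eilenberg complex $\Sym(H_*(M;\bQ) \oplus W)$. The differential replaces a pair of factors in $H_*(M;\bQ)$ by their intersection product in $W$, up to sign, and sums over all pairs.

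As $M$ is open, the class of a point has zero product with everything. So the complex is a polynomial algebra on this class tensored with $\Sym(V \oplus W)$. Since $s$ is injective, comparing dimensions shows that the relative Betti numbers of $s$ are those of $\Sym(V \oplus W)$. For $d$ odd this complex is $\Sym(V)$ with zero differential, and the claim follows.

Let $d$ be even, and put $\mu := \min(\mu_1,\mu_2)$. We use the dual cochain algebra $A := \Sym(V^* \oplus W^*)$. Its differential vanishes on $V^*$ and sends $W^*$ to $\Sym^2 V^*$. We write $V_{\mathrm{ev}}$, $V_{\mathrm{odd}}$ and so on for the parts of even and odd degree.

\subsection{The lower bound}

Following Halperin \cite{Halperin}, filter $A$ by the number of factors from $V^*_{\mathrm{odd}}$. The associated graded complex $A_0$ is the Koszul complex of the quadrics given by the coordinates of $v \mapsto v \cdot v$ on $V_{\mathrm{ev}}$, tensored with $\Sym(V^*_{\mathrm{odd}} \oplus W^*_{\mathrm{ev}})$. So $H(A_0)$ is a finitely generated module over the polynomial ring $\Sym(V^*_{\mathrm{ev}} \oplus W^*_{\mathrm{ev}})$, and is annihilated by these quadrics.

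If $v \in V_{\mathrm{ev}} \otimes \bC$ has $v \cdot v = 0$, then so does its lowest non-zero homogeneous component. Thus $v$ has no components of degree less than $\mu_1$. By the Nullstellensatz, $V_j^*$ acts nilpotently on $H(A_0)$ for even $j<\mu_1$. Hence $H(A_0)$ is finitely generated over
$$P := \Sym\Big(W^*_{\mathrm{ev}} \oplus \bigoplus_{j \geq \mu_1 \text{ even}} V_j^*\Big).$$
If $\mu = \infty$ then $P=\bQ$, and $\rho(n)=\infty$ for large $n$. Otherwise every generator of $P$ has $\deg \geq \mu\wt$, so $\rho(n) - \mu n$ is bounded below.

\subsection{The upper bound}

Suppose first that $\mu=\mu_1<\infty$, and let $0 \neq v \in V_{\mu} \otimes \bC$ have $v \cdot v=0$. Then $v^n$ is a cycle. It is not a boundary, as boundaries lie in the ideal generated by $W$. So $\rho(n) \leq \mu n$.

Now suppose that $\mu = \mu_2 < \mu_1$. Then $\mu$ is an integer and $r := \dim W_{2\mu}$ is positive. Give $A$ a further grading $\gamma$ by
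$$\gamma(V_j^*) = 2j-2\mu-1, \qquad \gamma(W_i^*) = 2i-4\mu.$$
The differential preserves $\gamma$. The only generators of $A$ with $\gamma=0$ are those in $W^*_{2\mu}$, and all other generators of $P$ have $\gamma>0$. So $\gamma$ is bounded below on $H(A_0)$, and each $\gamma$-homogeneous part of $H(A_0)$ is finitely generated over $\Sym(W_{2\mu}^*)$. It follows that $\gamma$ is bounded below on $H(A)$, and that $\deg - \mu\wt$ is bounded on each $\gamma$-homogeneous part of $H(A)$. It suffices to show that one such part is non-zero in infinitely many weights.

Let $\chi(x,u)$ be the series whose coefficient of $x^nu^g$ is the Euler characteristic of $H(A)$ in weight $n$ and $\gamma$-degree $g$. As $\gamma$ is bounded below, $\chi \in \bQ[[x]]((u))$. Computing Euler characteristics in $A$ gives
$$\chi(x,u) \prod_{a \text{ even}} (1-x^{\wt a}u^{\gamma(a)}) = \prod_{a \text{ odd}} (1-x^{\wt a}u^{\gamma(a)}),$$
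where $a$ runs through a homogeneous basis of $V^* \oplus W^*$. Compare the coefficients of the lowest powers of $u$. A factor with $\gamma(a) \neq 0$ contributes a signed power of $x$. The factors with $\gamma(a)=0$ contribute $(1-x^2)^r$ on the left. So the lowest coefficient of $\chi$ is $\pm x^k(1-x^2)^{-r}$ for some $k$, and this has infinitely many non-zero terms. This proves Theorem \ref{thm:Slopes}(iii).

\section{Surfaces}\label{sec:Surfaces}

The rational case of the next lemma is in \cite{Vassiliev}.

\begin{lem}\label{lem:Moebius}
If $M$ is the M\"obius band and $\bF$ does not have characteristic $2$, then $s : C_n(M) \to C_{n+1}(M)$ is an $\bF$-homology isomorphism for all $n \geq 1$.
\end{lem}
\begin{proof}
Let $\Gamma$ be the space of those sections of the fibrewise one-point compactification of the tangent bundle which equal $\infty$ on the boundary. Let $\Gamma_0$ be the component of the section at infinity. By McDuff's theorem \cite{McDuff}, the stable homology of $C_n(M)$ is $H_*(\Gamma_0)$. The maps $s$ are injective and $C_1(M) \simeq S^1$, so it is enough to show that $\Gamma_0$ has the $\bF$-homology of a circle.

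The M\"obius band is an interval bundle over $S^1$. So $\Gamma$ is the space of sections of a bundle over $S^1$ with fibre $\Omega S^2$. The monodromy $\theta$ reverses loops and applies a reflection of $S^2$. A reflection acts by $-1$ on $\pi_2(S^2)$. It fixes the Hopf map, and hence acts by $+1$ on $\pi_k(S^2)$ for $k \geq 3$. Therefore $1-\theta_*$ is zero on $\pi_1(\Omega S^2)$ and is multiplication by $2$ on all higher homotopy groups. The exact sequence
$$\pi_{k+1}(\Omega S^2) \overset{1-\theta_*}\lra \pi_{k+1}(\Omega S^2) \lra \pi_k(\Gamma_0) \lra \pi_k(\Omega S^2) \overset{1-\theta_*}\lra \pi_k(\Omega S^2)$$
shows that $\pi_1(\Gamma_0)$ surjects onto $\bZ$ with kernel $\bZ/2$, and that the higher homotopy groups of $\Gamma_0$ are finite $2$-groups. The resulting map $\Gamma_0 \to S^1$ thus has $\bF$-acyclic homotopy fibre.
\end{proof}

\begin{thm}\label{thm:NonOrientable}
If $M$ is a non-orientable surface and $\bF$ does not have characteristic $2$, then $\rho(n) \geq n$ for every $X$. That is, $s : C_n(M;X) \to C_{n+1}(M;X)$ is an $\bF$-homology isomorphism in degrees $* \leq n$.
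\end{thm}
\begin{proof}
First let $X=*$. We use Segal's filtration, as in \cite{KM}. Choose a finite union $K \subset M$ of disjoint properly embedded lines, away from the support of the stabilisation, such that $M \setminus K$ is a M\"obius band. Filter $C_n(M)$ by the open sets $U_j$ of configurations with at most $j$ points on $K$. The difference $U_j \setminus U_{j-1} = C_{n-j}(M \setminus K) \times C_j(K)$ is a closed submanifold of $U_j$ with trivial normal bundle of rank $j$. Hence
$$H_*(U_j,U_{j-1}) \cong H_{*-j}(C_{n-j}(M \setminus K) \times C_j(K)),$$
compatibly with $s$. Lemma \ref{lem:Moebius} gives $\rho(n) \geq n$ for the M\"obius band. So the relative homology of $s$ on the $j$th filtration quotient vanishes in degrees less than $j+(n-j)=n$, as required.

For general $X$, split $S_*(X) \simeq \bF \oplus \widetilde{H}_*(X)$ using the basepoint. The relative chains of $s$ split as the sum over $j$ of
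$$\Big(S_*\big(\widetilde{C}_n(M)/\Sigma_{n-j},\ \widetilde{C}_{n-1}(M)/\Sigma_{n-1-j}\big) \otimes \widetilde{H}_*(X)^{\otimes j}\Big)_{h\Sigma_j},$$
where the second space is empty if $j=n$. Both spaces fibre over $\widetilde{C}_j(M)$, and the map between them covers a homotopy equivalence. On fibres it is the stabilisation map $C_{n-j-1} \to C_{n-j}$ for $M$ with $j$ punctures. By the unlabelled case, the pair has no homology in degrees less than $n-j$. As $\widetilde{H}_*(X)^{\otimes j}$ lies in degrees at least $j$, the result follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Slopes}}

Part (iii) was proved in \S\ref{sec:Rational}. For (i), we have $\rho(n) \geq n/2$ by \cite[Theorem A]{RW}. The $k$th power of the generator of $H_1(C_2(\bR^2);\bF_2)$, placed in a ball in $M$, maps to $(Q_1\sigma)^k \in H_k(B\Sigma_{2k};\bF_2)$. The ring $\bigoplus_n H_*(B\Sigma_n;\bF_2)$ is polynomial, with $\sigma$ and $Q_1\sigma$ among its generators \cite[I \S 4]{CLM}. So this class is not divisible by $\sigma$, and $\rho(2k) \leq k$.

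For (ii), the case $d \geq 3$ is Theorem \ref{thm:Main}, and the M\"obius band is Lemma \ref{lem:Moebius}. Any other non-orientable surface has negative Euler characteristic, so $H_1(M;\bQ^{\ori}) \neq 0$, and its rational slope is $1$ by (iii). The slope over $\bF_p$ is at most the rational one, and it is at least $1$ by Theorem \ref{thm:NonOrientable}.

For orientable surfaces, Himes \cite{Himes} proved that the slope is at least $(p-1)/p$. Let $\beta_0 \in H_{2p-2}(C_{2p}(\bR^2);\bF_p)$ be the polynomial generator. Suppose first that $M$ has one boundary component. Bianchi and Stavrou prove that $\bigoplus_n H_*(C_n(M);\bF_p) \cong \bF_p[\sigma] \otimes J$, with $\beta_0$ acting on the factor $J$ \cite[Theorem B]{BS}. They also prove that adding a genus-one handle, together with a point running around a non-separating curve in it, is injective on homology \cite[Corollary B.2]{BS}. Starting from the disc, the second result gives a class which no power of $\beta_0$ annihilates. By the first there is such a class in $J$. So the slope is at most $(2p-2)/2p$. Finally, any orientable $M$ retracts, through embeddings and up to isotopy, onto the surface of the same genus with one boundary component. The same bound therefore holds for $M$. \qed

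\section{Closed manifolds}\label{sec:Closed}

We prove Theorem \ref{thm:Closed} by the method of \cite[\S 9]{RW} and \cite{KMClosed}. Put $A_{n,i} := H_i(C_n(M \setminus *);\bF_p)$, and let $\sigma$ denote stabilisation at the puncture. By \cite[\S 9]{RW} there is an exact sequence
$$A_{n-1,i-d+1} \overset{\Delta}\lra A_{n,i} \lra H_i(C_n(M);\bF_p) \lra A_{n-1,i-d} \overset{\Delta}\lra A_{n,i-1},$$
and $\Delta\sigma = \sigma\Delta+\tau$. Here $\tau$ is multiplication by a class in $H_{d-1}(C_2(\bR^d))$, which is zero if $d$ is odd. It commutes with $\sigma$, as both come from configurations in $\bR^d$. Hence $\Delta\sigma^\ell = \sigma^\ell\Delta$.

Let $i \leq \lambda_p(n+1)-c$. As $\lambda_p<2 \leq d-1$, we have $i-d+1<\lambda_p n-c$. By Theorem \ref{thm:Main}, $\sigma^\ell$ is then an isomorphism on the sources of both maps $\Delta$ above. It is injective on their targets. So the ranks and nullities of these two maps do not change when $n$ is replaced by $n+\ell$, and
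$$\dim H_i(C_{n+\ell}(M);\bF_p) - \dim H_i(C_n(M);\bF_p) = \dim A_{n+\ell,i} - \dim A_{n,i}.$$
By Theorem \ref{thm:Main} the right-hand side is zero if $i<\lambda_p(n+1)-c$. It is positive if $i = \lambda_p(n+1)-c = \rho(n+1)$, and by the same theorem this occurs for infinitely many $n$. \qed

\end{document}
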